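# Donsker–Varadhan large deviations for equations driven by fractional Brownian motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove long-time large deviation principles for the occupation measure and the empirical process of a dissipative differential equation driven by fractional Brownian motion, for every Hurst parameter $H\ne\frac12$. The noise is not small and the drift need not be contractive. For $H<\frac12$ the speed is $T$. For $H>\frac12$ the speed is $T^{2-2H}$, the rate function is explicit, and the noise may be multiplicative. For additive noise with $H>\frac12$ we also prove a weak principle at speed $T$ and identify its zero set.

## 1. Introduction

Let $B$ be a $d$-dimensional fractional Brownian motion (fBm) with Hurst parameter $H\ne\frac12$, and consider

$$dX_t=b(X_t)\,dt+\sigma(X_t)\,dB_t,\qquad X_0=x\in\mathbb R^d. \tag{1}$$

We determine the large deviations of $\ell_T=\frac1T\int_0^T\delta_{X_t}\,dt$ as $T\to\infty$.

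### 1.1 Previous results

For $H=\frac12$ this is the theory of Donsker and Varadhan [6], which rests on the Markov property. For $H\neq\frac12$, unique ergodicity is due to Hairer [10] for additive noise, and to Hairer and Ohashi [12] for multiplicative noise with $H>\frac12$. Budhiraja [3, §4.1] formulates the large deviation problem for $\ell_T$, at speed $T$, as the motivation for an infinite-horizon variational formula. To my knowledge, no large deviation principle (LDP) for $\ell_T$ was known for nonlinear equations. The closest results are these.

- Saussereau [17] for $H>\frac12$, and Varvenne [19] for all $H$, prove concentration bounds $\exp(-cr^2T^{\min(1,2-2H)})$ for time averages of Lipschitz functions. These are upper bounds only, and they require a globally contractive drift.
- Li and Sieber [14] and Pagès and Panloup [15] obtain convergence rates that allow slightly non-contractive drifts.
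- Valov and Meerson [18] study anomalous speeds for the linear equation by methods of theoretical physics.
- For Gaussian sequences with continuous spectral density, see [7]. Bolthausen and Deuschel [1] found a two-speed picture for the lattice free field. It is the model for the form of our results when $H>\frac12$.
- The LDPs of Inahama, Xu and Yang [13] and of Gailus and Gasteratos [9] concern small fractional noise on a fixed time interval, with a fast variable driven by Brownian motion.

### 1.2 Setting

Put $\beta=H-\frac12$ and $s_T=T^{\min(1,2-2H)}$. Let $g(t)=t^\beta/\Gamma(1+\beta)$ for $t>0$ and $g(t)=0$ otherwise. Set $k_t(r)=g(t-r)-g(-r)$.

Filtrations are indexed by $\mathbb R$ and satisfy the usual conditions. A Brownian motion $W$ is two-sided with $W_0=0$, and for $s<t$ the increment $W_t-W_s$ is $\mathcal F_t$-measurable and independent of $\mathcal F_s$. We use the Mandelbrot–Van Ness representation, absorbing its normalising constant into $\sigma$:

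$$B_t=\int_{\mathbb R}k_t(r)\,dW_r,\qquad (Kv)_t=\int_{\mathbb R}k_t(r)v_r\,dr .$$

We write $\|\cdot\|$ for the norm of $L^2(\mathbb R)$ and $\|\cdot\|_2$ for that of $L^2(\mathbb P)$. We assume one of the following, with $\kappa>0$.

**(Add)** $\sigma$ is a constant invertible matrix, $b$ is locally Lipschitz, and for some $n_0\ge2$,
$$\langle b(y+z),y\rangle\le-\kappa|y|^2+C(1+|z|)^{n_0}.$$

**(Mult)** $H>\frac12$; $b$ and $\sigma$ are smooth; $\sigma,\sigma^{-1},\nabla\sigma,\nabla b$ are bounded; and $\langle b(y),y\rangle\le C-\kappa|y|^2$. The integral in (1) is a Young integral.

Condition (Add) covers the drifts of [10], and multi-well drifts such as $b(y)=\lambda y-|y|^2y$ for every $\lambda$. Condition (Mult) is the hypothesis of [12], up to a rescaling of space.

Let $\Phi(y_0,z)$ be the solution of $dy=b(y)dt+\sigma(y)dz$ on $\mathbb R_+$. Give $\mathcal X=C(\mathbb R_+;\mathbb R^d)$ the locally uniform topology, and spaces of probability measures the weak topology. For $y\in\mathcal X$ put

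$$L_T(y)=\frac1T\int_0^T\delta_{y_{t+\cdot}}\,dt\in\mathcal P(\mathcal X),\qquad \widehat L_T(y)=\int_0^1\delta_{(s,\,y_{Ts+\cdot})}\,ds\in\mathcal P([0,1]\times\mathcal X).$$

We omit the argument when $y$ is the solution of (1).

**Definition.** A *stationary system* consists of a Brownian motion $W$, a progressive process $v$ with primitive $V=\int_0^\cdot v$, and continuous processes $X,Z$ on $\mathbb R$ with $Z_0=0$, such that:

- **(S1)** $X_t$ and $Z_t-Z_s$ ($s\le t$) are $\mathcal F_t$-measurable. The law of $(X,Z,W,V)$ is invariant under the shifts $\theta_s$, which replace $X$ by $X_{s+\cdot}$ and $Z,W,V$ by their increments from time $s$. The *cost* $\frac12\mathbb E\int_0^1|v|^2$ is finite.
- **(S2)** $X_{s+\cdot}=\Phi(X_s,Z_{s+\cdot}-Z_s)$ for all $s$.
- **(S3)** $Z_t=B_t+\int_{\mathbb R}\tilde k_t(r)v_r\,dr+tA$ for all $t$, where
$$(\tilde k_t,A)=(k_t,\,0)\ \text{ if }H<\tfrac12,\qquad (\tilde k_t,A)=(k_t-tk_1,\ Z_1-B_1)\ \text{ if }H>\tfrac12 .$$

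The *law* of the system is the law of $X|_{\mathbb R_+}$.

As $r\to-\infty$, $\tilde k_t(r)$ is $O(|r|^{\beta-1})$ if $\beta<0$ and $O(|r|^{\beta-2})$ if $\beta>0$. Integrating over $(-R,\infty)$ and letting $R\to\infty$, we find

$$\tilde k_t\in L^1(\mathbb R),\qquad \int_{\mathbb R}\tilde k_t=0. \tag{2}$$

Thus (S3) makes sense. It also shows that $Z$ is locally Hölder of every order below $H$: the remote past of $v$ contributes a smooth term, and the rest is controlled by Cauchy–Schwarz.

An *$a$-equilibrium* is a stationary system with $v=0$ and $A=a$. Here $a\in\mathbb R^d$ if $H>\frac12$, and $a=0$ if $H<\frac12$. It is an adapted stationary solution of (1) with drift $b+\sigma a$. By Proposition 7, all $a$-equilibria have the same law $\Pi_a$. Let $\pi_a$ be its time-zero marginal.

### 1.3 New results

For $H>\frac12$ and $\alpha\in L^2([0,1];\mathbb R^d)$, let

$$S(\alpha)=\inf\{\tfrac12\|u\|^2:\ (Ku)'=\alpha\text{ on }[0,1]\}.$$

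This is the Schilder action of the path $\int_0^\cdot\alpha$ for fBm on $[0,1]$.

**Theorem 1.** *Let $H>\frac12$ and assume (Add) or (Mult). Then $\widehat L_T$ and $L_T$ satisfy LDPs with speed $T^{2-2H}$ and respective good rate functions*

$$\widehat I(\mu)=\inf\{S(\alpha):\mu=ds\,\Pi_{\alpha(s)}(dy)\},\qquad I(Q)=\inf\Big\{S(\alpha):Q=\int_0^1\Pi_{\alpha(s)}\,ds\Big\}.$$

**Theorem 2.** *Assume (Add). Let $J(Q)$ be the infimum of the costs of stationary systems with law $Q$, with $\inf\emptyset=\infty$. Then $J$ is convex and lower semicontinuous, and for open $G$ and compact $F$ in $\mathcal P(\mathcal X)$,*

$$\liminf_{T\to\infty}\tfrac1T\log\mathbb P(L_T\in G)\ge-\inf_GJ,\qquad \limsup_{T\to\infty}\tfrac1T\log\mathbb P(L_T\in F)\le-\inf_FJ .$$

*(a) If $H<\frac12$, then $J$ is good, the upper bound holds for all closed $F$, and $J$ vanishes only at $\Pi_0$.*

*(b) If $H>\frac12$, then $J(Q)=0$ if and only if $Q=\int\Pi_a\,\lambda(da)$ for some $\lambda\in\mathcal P(\mathbb R^d)$.*

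**Corollary 3.** *Assume (Add) or (Mult).*

*(i) The occupation measure $\ell_T$ satisfies an LDP with speed $s_T$ and a good rate function that vanishes only at $\pi_0$. Its value at $\nu$ is*
$$\inf\Big\{S(\alpha):\nu=\int_0^1\pi_{\alpha(s)}ds\Big\}\ \text{ if }H>\tfrac12,\qquad \inf\{J(Q):Q\text{ has time-zero marginal }\nu\}\ \text{ if }H<\tfrac12.$$

*(ii) Let $H>\frac12$ and let $f$ be bounded and Lipschitz. The slow motion $\dot U^\delta_s=f(U^\delta_s,X_{s/\delta})$, $U_0^\delta=\varphi_0$, satisfies an LDP in $C[0,1]$ as $\delta\to0$, with speed $\delta^{2H-2}$. The rate of a path $\varphi$ started at $\varphi_0$ is*
$$\inf\Big\{S(\alpha):\dot\varphi_s=\int f(\varphi_s,y)\,\pi_{\alpha(s)}(dy)\Big\}.$$

Multiplicative noise with $H<\frac12$ is not treated.

### 1.4 Method

The starting point is the idea of [13]. One applies the Boué–Dupuis formula to the Brownian motion underlying the fBm, and then Khasminskii averaging to the controlled equation. When the time-scale ratio $\delta$ is $o(\varepsilon)$, where $1/\varepsilon$ is the speed, the control becomes negligible on the fast scale.

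For $H>\frac12$ our problem has no small noise, but it lies in this regime with $\delta=1/T$ and $\varepsilon=T^{2H-2}$. The control disappears from $W$. It survives in $B$, through the memory, as a slowly varying drift $\alpha(t/T)$.

At speed $T$ the control does not disappear, and we need a substitute for the Markov property. We show in §5 that one infinite past can be exchanged for another at cost $o(T)$.

## 2. Tools

Fix $\gamma\in(0,H)$, with $\gamma>\frac12$ if $H>\frac12$. Write $\beta_+=\max(\beta,0)$.

### 2.1 The variational formula

A *control* is a progressive process $v$ on $\mathbb R$ with $\mathbb E\|v\|^2<\infty$. Put $X^v=\Phi(x,B+Kv)$. On any filtered space carrying $W$, and for bounded measurable $F$,

$$-\log\mathbb Ee^{-F(X)}=\inf_v\mathbb E\big[\tfrac12\|v\|^2+F(X^v)\big]. \tag{3}$$

This is the Boué–Dupuis formula [2], in its version for general filtrations [4, Theorem 8.3]. To reduce to a bounded time interval, take an increasing diffeomorphism $h:\mathbb R\to(0,1)$ and the Brownian motion $\widetilde W_{h(t)}=\int_{-\infty}^t\sqrt{h'}\,dW$. This time change preserves adaptedness and the $L^2$ norm of controls. The law of $W+\int v$ is absolutely continuous with respect to that of $W$. Approximating $k_t$ by step functions therefore shows that this shift turns $B$ into $B+Kv$.

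Taking $F$ to be a multiple of $1_{E^c}$, for a Borel set $E\subset\mathcal X$, gives two consequences.

**(V1)** If $\mathbb P(X\in E)\ge e^{-\lambda}$ and $\epsilon>0$, some control has $\frac12\mathbb E\|v\|^2\le\lambda+1$ and $\mathbb P(X^v\notin E)\le\epsilon$.

**(V2)** For every control $v$ and every $M>0$,
$$-\log\big(\mathbb P(X\in E)+e^{-M}\big)\le\tfrac12\mathbb E\|v\|^2+M\,\mathbb P(X^v\notin E).$$

### 2.2 A priori bounds

Let $[z]_j$ be the $\gamma$-Hölder seminorm of $z$ on $[j,j+1]$. For $T\ge1$ set

$$\omega(z)=\sum_{j\ge0}2^{-j}[z]_j,\qquad N_T(z)=\frac1T\sum_{j\ge0}2^{-(j-T)_+}[z]_j .$$

**Lemma 4.** *There is $p\in(0,1]$ such that $y=\Phi(x,z)$ satisfies*

$$\frac1T\int_0^T\big(|y_t|^p+\omega(z_{t+\cdot})\big)\,dt\le C(1+N_T(z)). \tag{4}$$

*Proof.* The bound on the $\omega$ term follows from $[z_{t+\cdot}]_j\le[z]_{\lfloor t\rfloor+j}+[z]_{\lfloor t\rfloor+j+1}$. For the other term it suffices to show, for every initial point, that

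$$|y_t|\le e^{-\kappa t/2}|y_0|+C(1+[z]_0)^{1/p},\qquad 0\le t\le1. \tag{5}$$

One then takes $p$-th powers, iterates over unit intervals and sums.

Under (Add), $u=y-\sigma z$ satisfies $\frac d{dt}|u|^2\le-2\kappa|u|^2+C(1+[z]_0)^{n_0}$. This gives (5) with $p=2/n_0$.

Under (Mult), take $[s,s+h]\subset[0,1]$ with $h^\gamma(1+[z]_0)\le\epsilon$, and let $[y]$ be the Hölder seminorm on this interval. Young's estimate gives
$$[y]\le Ch^{1-\gamma}(1+|y_s|+h^\gamma[y])+C[z]_0(1+h^\gamma[y]).$$
For small $\epsilon$ this yields $h^\gamma[y]\le C(1+h|y_s|)$, and hence $|\int_s^t\sigma(y)dz|\le C\epsilon(1+h|y_s|)$ on the interval. Compare $y$ with the flow of $b$ by Gronwall's lemma. For a fixed small $\epsilon$ we get
$$|y_{s+h}|\le(e^{-\kappa h}+C\epsilon h)|y_s|+C\le e^{-\kappa h/2}|y_s|+C.$$
At most $C(1+[z]_0)^{1/\gamma}$ such steps give (5) with $p=\gamma$. ∎

The bound (5) excludes explosion. By the standard continuity of solutions of ordinary and Young equations [8, Ch. 8], and by Arzelà–Ascoli, the sets

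$$\mathcal C_R=\{(y,z):\ z_0=0,\ y=\Phi(y_0,z),\ |y_0|^p+\omega(z)\le R\}$$

are compact in $\mathcal X^2$.

**Lemma 5.** *We have $\mathbb EN_T(B)\le C$ and $N_T(Kv)\le Cs_T^{-1/2}\|v\|$. Moreover, $L_T$ is exponentially tight at speed $s_T$.*

*Proof.* The first bound follows from stationarity of increments. Next,

$$[Kv]_i\le C\sum_{j\le i}(1+i-j)^{\beta-1}\|v\|_{L^2[j,j+1]}.$$

For $j\ge i-1$ this uses $\|k_t-k_s\|=C|t-s|^H$, and for the other $j$ it uses the mean value theorem.

Sum over $n$ consecutive values of $i$. The coefficient of $\|v\|_{L^2[j,j+1]}$ is at most $Cn^{\beta_+}$ for the $2n$ largest values of $j$. It is at most $Cn\,l^{\beta-1}$ when $j$ is at distance $l\ge n$ from the block. By Cauchy–Schwarz, the sum is at most $Cn^{1/2+\beta_+}\|v\|$. Taking blocks of length $n=\lceil T\rceil$ proves the second bound.

The Cameron–Martin space of $B$ is $KL^2$, so Borell's concentration inequality gives $\mathbb P(N_T(B)>C+M)\le e^{-cM^2s_T}$. Off this event, (4) shows that for every $R$ the measure $L_T$ gives mass at most $C'(1+M)/R$ to the complement of the first projection of $\mathcal C_R$. By Prokhorov's theorem, such measures form a compact set. ∎

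### 2.3 Producing a prescribed drift

Let $\check g(t)=t^{-\beta}/\Gamma(1-\beta)$ for $t>0$, and $\check g(t)=0$ otherwise. Let $q$ have compact support in $\mathbb R_+$ and be piecewise $\gamma$-Hölder, with finitely many pieces. Put $Dq=(\check g*q)'$. Explicitly (see [16, §§2, 13]),

$$Dq(t)=\int_0^\infty\check g'(r)\big(q(t-r)-1_{\{\beta>0\}}q(t)\big)\,dr .$$

Thus $Dq$ is progressive when $q$ is. Since $g*\check g(t)=t_+$,

$$(KDq)_t=\int_0^tq,\qquad t\ge0. \tag{6}$$

We use two estimates.

**(D1)** If $q=\rho1_{[s,s+1)}$, then $\|Dq\|\le C\|\rho\|_{C^\gamma[s,s+1]}$.

Indeed, take $s=0$ and $\|\rho\|_{C^\gamma}=1$. The explicit formula bounds $|Dq(t)|$ by $C(t^{-\beta_+}+|t-1|^{-\beta_+})$ on $(0,2)$, and by $Ct^{-1-\beta}$ for $t\ge2$. Both bounds are square integrable because $|\beta|<\frac12$.

**(D2)** With $\operatorname{Var}$ denoting total variation on $\mathbb R$,
$$\|Dq\|_{L^2[0,T]}\le\begin{cases}CT^{-\beta}\|q\|,&\beta<0,\\ CT^{1/2-\beta}\operatorname{Var}(q),&\beta>0.\end{cases}$$

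This is Young's convolution inequality, applied to $Dq=\check g'*q$ and $Dq=\check g*dq$ respectively.

## 3. Limits of controlled equations

Let $T_n\to\infty$, let $v^n$ be controls, and write $X^n=X^{v^n}$, $Z^n=B+Kv^n$ and $V^n=\int_0^\cdot v^n$. Extend $X^n$ by $x$ to negative times. Let $\tau_n$ be uniform on $[0,T_n]$ and independent of everything else. Then $X^n_{\tau_n+\cdot}$ has law $\mathbb EL_{T_n}(X^n)$.

**Lemma 6.** *Suppose that $\limsup\mathbb E\|v^n\|^2/(2T_n)\le c<\infty$, and that either*

*(i) $\mathbb E\|v^n\|^2\le Cs_{T_n}$, or*

*(ii) (Add) holds and the measures $\mathbb EL_{T_n}(X^n)$ are tight.*

*Then $\theta_{\tau_n}(X^n,Z^n,W,V^n,B)$ is tight for the locally uniform topology. Every limit is a stationary system of cost at most $c$, together with its fBm.*

*Proof.* In case (i), Lemmas 4 and 5 show that $\theta_{\tau_n}(X^n,Z^n)$, restricted to $\mathbb R_+$, lies in $\mathcal C_R$ with probability at least $1-C/R$. In case (ii), the increments of $Z^n$ are the continuous function $\sigma^{-1}(y-y_0-\int_0^\cdot b(y))$ of the path $y$. In both cases the pair is tight on $\mathbb R_+$, and its limits satisfy (S2) for $s=0$.

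The law of $\theta_{\tau_n}(W,B)$ does not depend on $n$. For every $r$,

$$\mathbb E|v^n_{\tau_n+r}|^2\le\mathbb E\|v^n\|^2/T_n\le2c+o(1). \tag{7}$$

Hence $\theta_{\tau_n}V^n$ is tight. By lower semicontinuity, its limits have the form $\int_0^\cdot v$ with $\mathbb E\int_s^t|v|^2\le2c(t-s)$.

The laws of $\tau_n$ and $\tau_n+s$ differ by $O(|s|/T_n)$ in total variation. This gives tightness on the whole line and stationarity of every limit. In particular (S2) holds for all $s$.

Since $k_{s+t}(r)-k_s(r)=k_t(r-s)$, the shifted processes satisfy (S3). If $\tilde k_t$ is replaced by a step function $f$, every term of (S3) becomes a continuous function of the paths. By (7), the error has expectation at most $C\|\tilde k_t-f\|_{L^1}$, uniformly in $n$ and also in the limit. By (2), (S3) passes to the limit.

Finally, in the shifted system, the increments of $W$ after time $t$ are independent of the values of $X^n$ and the increments of $Z^n,W,V^n$ before $t$. This independence survives weak limits. Give the limit the augmented filtration generated by these past variables, and take for $v$ the left derivative of $V$. Then (S1) holds. ∎

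**Proposition 7.** *For each admissible $a$, an $a$-equilibrium exists. All $a$-equilibria have the same law $\Pi_a$, which is ergodic and depends continuously on $a$. In any stationary system of cost zero, the conditional law of $X|_{\mathbb R_+}$ given $A$ is $\Pi_A$.*

Existence and uniqueness are essentially due to [10, 12]. We include a short proof covering (Add), in the spirit of the generalised couplings of [11].

*Proof. Existence.* The proof of Lemma 6(i) applies unchanged with $v^n=0$ and driver $Z^n_t=B_t+at$. It yields an $a$-equilibrium with

$$\mathbb E\big(|X_0|^p+\omega(Z)\big)\le C(1+|a|). \tag{8}$$

*The laws $Q^1,Q^2$ of any two $a$-equilibria are equivalent.* Under (Mult), [12, Theorem 1.1] applies to the drift $b+\sigma a$. It states that there is exactly one stationary solution such that, for every $t$, $X_t$ and the future of $B$ are conditionally independent given the past of $B$. Equilibria have this property, because the past increments of $B$ and of $W$ generate the same $\sigma$-field [10, §3]. So $Q^1=Q^2$.

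Under (Add), glue the laws of $(X^j_0,W^j|_{\mathbb R_-})$, $j=1,2$, along their common second marginal. Extend this common past by an independent Brownian motion. With $Z_t=B_t+at$, the process $X^j=\Phi(X^j_0,Z)$ has law $Q^j$. Put

$$\xi=X^1_0-X^2_0,\qquad \bar X_t=X^2_t+(1-t)_+\xi,\qquad q=1_{[0,1)}\,\sigma^{-1}\big(b(X^2)-b(\bar X)-\xi\big).$$

By (6), $\bar X=\Phi(X^1_0,Z+KDq)$. By (D1), $\|Dq\|<\infty$ almost surely. Stop $Dq$ when its energy reaches $M$, apply Girsanov's theorem, and let $M\to\infty$. This shows that the law of $\bar X$ is absolutely continuous with respect to $Q^1$. Since $\bar X=X^2$ after time $1$, stationarity gives $Q^2\ll Q^1$. The converse follows by symmetry.

*Ergodicity and uniqueness.* Let $E\subset\mathcal X$ be shift invariant with $Q^1(E)>0$. In the stationary system, the event $\{X|_{\mathbb R_+}\in E\}$ belongs to every $\mathcal F_t$: approximate it by cylinder events and shift them into the past. Conditioning on it therefore gives another $a$-equilibrium. Thus $Q^1\ll Q^1(\cdot\,|E)$, so $Q^1(E)=1$. Equivalent ergodic laws coincide, which proves uniqueness.

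*Continuity.* If $a_n\to a$, the equilibria in (8) are tight. As in Lemma 6, every limit is an $a$-equilibrium.

*Cost zero.* If $v=0$, then $A=(Z_t-Z_{t-1})-(B_t-B_{t-1})$ for every $t$. So $A$ is shift invariant and measurable with respect to every $\mathcal F_t$. Conditionally on $A$, the system is an $A$-equilibrium. ∎

## 4. Proof of Theorem 1

Here $0<\beta<\frac12$ and $s_T=T^{1-2\beta}=o(T)$.

The operator $u\mapsto(Ku)'=g'*u$ is compact from $L^2(\mathbb R)$ to $L^2[0,2]$. Indeed, the kernel $g'1_{(\epsilon,\infty)}$ gives a Hilbert–Schmidt operator, and the remainder has norm $O(\epsilon^\beta)$. Hence $S$ has compact level sets in $L^2[0,1]$.

By Proposition 7, the map $\Xi(\alpha)=ds\,\Pi_{\alpha(s)}(dy)$ is continuous on $L^2[0,1]$. So $\widehat I$ is good.

To a control $v^n$ associate $u^n(s)=T_n^\beta v^n(T_ns)$ and $\alpha^n=(Ku^n)'$. Scaling gives

$$\|u^n\|^2=\|v^n\|^2/s_{T_n},\qquad (Kv^n)'(t)=\alpha^n(t/T_n). \tag{9}$$

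**Lemma 8 (averaging).** *If $\mathbb E\|v^n\|^2\le Cs_{T_n}$ and $\alpha^n\to\alpha$ in law in $L^2[0,1]$, then $\widehat L_{T_n}(X^n)\to\Xi(\alpha)$ in law.*

*Proof.* It suffices to prove this along a subsequence of any given subsequence. By Lemma 6(i) with $c=0$, we may assume that the randomly shifted processes converge to a stationary system of cost zero. Denote its state process by $X^*$ and its random slope by $A$. Let

$$\tilde\alpha^n(s)=(Kv^n)_{T_ns+1}-(Kv^n)_{T_ns}=T_n\int_s^{s+1/T_n}\alpha^n .$$

Then $(X^n_{\tau_n+\cdot},\tilde\alpha^n(\tau_n/T_n))\to(X^*,A)$ in law.

By (9) and compactness, the $\alpha^n$ are tight in $L^2[0,2]$. Hence $\tilde\alpha^n-\alpha^n\to0$ in $L^2[0,1]$ in probability, and $\Xi(\tilde\alpha^n)\to\Xi(\alpha)$ in law.

Let $\psi$ be Lipschitz on $[0,1]$ and let $F\in C_b(\mathcal X)$. For $l\ge1$ put $F_l(y)=\frac1l\int_0^lF(y_{r+\cdot})\,dr$. Replacing $F$ by $F_l$ changes the integral of $\psi\otimes F$ against $\widehat L_{T_n}(X^n)$ by $O(l/T_n)$. Therefore

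$$\mathbb E\big|\big(\widehat L_{T_n}(X^n)-\Xi(\tilde\alpha^n)\big)(\psi\otimes F)\big|\le\frac{Cl}{T_n}+\|\psi\|_\infty\,\mathbb E\big|F_l(X^n_{\tau_n+\cdot})-\Pi_{\tilde\alpha^n(\tau_n/T_n)}(F)\big|.$$

As $n\to\infty$, the right side tends to $\|\psi\|_\infty\mathbb E|F_l(X^*)-\Pi_A(F)|$. By Proposition 7 and Birkhoff's theorem, this tends to $0$ as $l\to\infty$. Countably many functions $\psi\otimes F$ determine weak convergence, so the lemma follows. ∎

*Upper bound.* Let $E$ be closed, with $\limsup s_T^{-1}\log\mathbb P(\widehat L_T\in E)=-c>-\infty$. By (V1) there are $T_n\to\infty$ and controls $v^n$ such that
$$\tfrac12\mathbb E\|v^n\|^2\le(c+o(1))s_{T_n},\qquad \mathbb P(\widehat L_{T_n}(X^n)\in E)\to1.$$
By (9), $\mathbb ES(\alpha^n)\le c+o(1)$. Along a subsequence, $\alpha^n\to\alpha$ in law, and $\mathbb ES(\alpha)\le c$ by lower semicontinuity. Lemma 8 gives $\Xi(\alpha)\in E$ almost surely. Hence $\inf_E\widehat I\le c$.

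*Lower bound.* Let $G$ be open, and let $u\in L^2(\mathbb R)$ satisfy $\Xi((Ku)')\in G$. Use the deterministic control $v(t)=T^{-\beta}u(t/T)$. By Lemma 8, $\mathbb P(\widehat L_T(X^v)\in G)\to1$. Then (V2), with $M=(\frac12\|u\|^2+1)s_T$, gives
$$\liminf_{T\to\infty} s_T^{-1}\log\mathbb P(\widehat L_T\in G)\ge-\tfrac12\|u\|^2.$$

This proves the LDP for $\widehat L_T$. The LDP for $L_T$ follows by contraction. ∎

## 5. Proof of Theorem 2

Assume (Add). The main step is the lower bound.

**Proposition 9.** *Suppose a stationary system has law $Q$ and cost $c$. Then for every open $G\ni Q$,*
$$\liminf_{T\to\infty}\tfrac1T\log\mathbb P(L_T\in G)\ge-c.$$

*Proof.* We make the controlled solution follow $n$ independent copies of the system, one after another.

**Step 1: centring.** By the mean ergodic theorem, $\bar v=\lim_{t\to\infty}\frac1t\int_{-t}^0v$ exists in $L^2(\mathbb P)$. It is the conditional expectation of $V_1$ given the invariant $\sigma$-field, and it is measurable with respect to every $\mathcal F_t$. By (2), replacing $v$ by $v-\bar v$ preserves (S3). It does not increase the cost. We may therefore assume that $\phi(r)=\sup_{0\le t\le r}\|V_t\|_2$ satisfies

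$$\phi(r)\le\sqrt{2c}\,r,\qquad \phi(r)=o(r)\quad(r\to\infty). \tag{10}$$

**Step 2: concatenation.** Fix $n$, let $T\ge2n$, and put $t_i=iT/n$. Take independent copies $(X^i,Z^i,W^i,V^i)$, $0\le i<n$, with the product filtration.

From now on $W$ and $v$ denote the following Brownian motion and control. On $[t_i,t_{i+1})$ set $dW=dW^i$ and $v=v^i$. Outside $[0,T)$ set $dW=dW^0$ and $v=0$. Put
$$V=\int_0^\cdot v,\qquad Z=B+Kv,\qquad Y=W+V,\qquad Y^i=W^i+V^i.$$
Then

$$\tfrac12\mathbb E\|v\|^2\le cT,\qquad \|V_t-V_s\|_2\le n\,\phi(|t-s|\wedge T). \tag{11}$$

Although $dY=dY^i$ on $[t_i,t_{i+1})$, the drivers $Z$ and $Z^i$ have different increments there, because their pasts differ. For $t\ge t_i$ define the memory terms $P_i,R_i$ by

$$Z^i_t-Z^i_{t_i}=\int_{t_i}^tg(t-r)\,dY^i_r+P_i(t),\qquad Z_t-Z_{t_i}=\int_{t_i}^tg(t-r)\,dY_r+R_i(t). \tag{12}$$

Let $m=1$ if $\beta<0$, and $m=2$ if $\beta>0$. By (S3), $P_i$ and $R_i$ are adapted and smooth on $(t_i,\infty)$, with

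$$P_i^{(m)}(t)=\int_{-\infty}^{t_i}g^{(m)}(t-r)\,dY^i_r,\qquad R_i^{(l)}(t)=\int_{-\infty}^{t_i}g^{(l)}(t-r)\,dY_r\quad(l=1,2).$$

Put $\rho_i=P_i'-R_i'$. Use the Itô isometry for the Brownian parts, and integrate by parts in the control parts. With (11), this gives for $t\ge1$

$$\|\rho_i^{(m-1)}(t_i+t)\|_2\le Ct^{\beta+\frac12-m}+Cn\int_0^\infty(t+r)^{\beta-m-1}\phi(r)\,dr=:\eta(t)\,t^{\beta+1-m}. \tag{13}$$

The boundary terms vanish and the integral converges because $\beta-m<-1$. The function $\eta$ does not depend on $T$. Substituting $r=ts$ and using (10) with dominated convergence shows that $\eta$ is bounded and tends to $0$ at infinity.

**Step 3: exchanging the past costs $o(T)$.** Let

$$q^0=\sum_{i<n}\rho_i\,1_{[t_i+1,\ t_{i+1}+1)} .$$

We claim that, as $T\to\infty$ with $n$ fixed,

$$T^{-1/2}\|Dq^0\|_{L^2[0,T]}\to0\quad\text{in probability}. \tag{14}$$

If $\beta<0$, then (13) gives $\mathbb E\|q^0\|^2\le n\int_1^{T+1}\eta(t)^2t^{2\beta}dt=o(T^{1+2\beta})$. Now (D2) proves (14).

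If $\beta>0$, by (D2) it suffices to show that $T^{-\beta}\operatorname{Var}(q^0)\to0$ in probability. We have

$$\operatorname{Var}(q^0)\le2\sum_{i<n}\Big(|\rho_i(t_i+1)|+\int_1^{T+1}|\rho_i'(t_i+t)|\,dt\Big).$$

By (13), each integral has expectation $o(T^\beta)$. By stationarity, $P_i'(t_i+1)$ and the Brownian part of $R_i'(t_i+1)$ have laws that do not depend on $T$. By integration by parts and (11), the control part of $R_i'(t_i+1)$ has $L^2(\mathbb P)$ norm at most

$$Cn\int_0^\infty r^{\beta-2}\phi(r\wedge T)\,dr=CnT^\beta\int_0^\infty s^{\beta-2}\,\frac{\phi(T(s\wedge1))}{T}\,ds=o(T^\beta).$$

The last step uses (10) and the integrability of $s^{\beta-2}(s\wedge1)$. This proves (14).

**Step 4: matching the states.** Let $\bar Z=Z+\int_0^\cdot q^0$. By (12), on $[t_i+1,t_{i+1}+1]$,

$$d\bar Z_t=dZ^i_t+d\Big(\int_{t_i}^tg(t-r)\,d(Y-Y^i)_r\Big). \tag{15}$$

The integral vanishes for $t\le t_{i+1}$. So $d\bar Z=dZ^i$ on $[t_i+1,t_{i+1}]$.

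Define a continuous adapted path $\bar X$ with $\bar X_0=x$ as follows. On $[t_i,t_i+1]$ it solves the equation driven by $\bar Z$. On $[t_i+1,t_{i+1}]$ set

$$\bar X_t=X^i_t+(t_i+2-t)_+\,\xi_i,\qquad \xi_i=\bar X_{t_i+1}-X^i_{t_i+1}.$$

Then $\bar X=\Phi(x,\bar Z+\int_0^\cdot q^1)$ on $[0,T]$, where

$$q^1=\sum_{i<n}1_{[t_i+1,\,t_i+2)}\,\sigma^{-1}\big(b(X^i)-b(\bar X)-\xi_i\big).$$

For $i\ge1$ we have $\bar X_{t_i}=X^{i-1}_{t_i}$. By (15) with index $i-1$, the increments of $\bar Z$ on $[t_i,t_i+1]$ are a fixed function of the copies $i-1$ and $i$, shifted by $t_i$. On $[0,1]$, $\bar Z=Z$ does not depend on $T$.

Hence, for each $i$, the law of $(\xi_i,X^i_{t_i+\cdot})$ does not depend on $T$. The same is then true of the $C^\gamma$ norm of the $i$-th piece of $q^1$, which is finite because $b$ is locally Lipschitz. By (D1), $\|Dq^1\|$ is bounded in probability.

**Step 5: conclusion.** Put $w=1_{[0,T]}D(q^0+q^1)$. It is progressive, and by (6), $\Phi(x,B+K(v+w))=\bar X$ on $[0,T]$. By Steps 3 and 4, there are $\epsilon_T\to0$ with $\mathbb P(\|w\|^2\ge\epsilon_TT)\to0$.

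Let $w^*$ be $w$ switched off when its energy reaches $\epsilon_TT$, and let $u=v+w^*$. Then $\frac12\mathbb E\|u\|^2\le(c+o(1))T$. With probability tending to one, $X^u=X^i$ on $[t_i+2,t_{i+1}]$ for every $i$.

By Birkhoff's theorem, $L_t(X^0)$ converges almost surely to a random measure $\Lambda$ with mean $Q$. Therefore $L_T(X^u)$ converges in law to $\frac1n\sum_{i<n}\Lambda_i$, where the $\Lambda_i$ are independent copies of $\Lambda$. By (V2),

$$\limsup_{T\to\infty}-\frac1T\log\big(\mathbb P(L_T\in G)+e^{-(c+1)T}\big)\le c+(c+1)\,\mathbb P\Big(\frac1n\sum_{i<n}\Lambda_i\notin G\Big).$$

By the law of large numbers, the last probability tends to $0$ as $n\to\infty$. ∎

*Proof of Theorem 2.* Proposition 9 is the lower bound. For the upper bound, fix a metric on $\mathcal P(\mathcal X)$ and define the lower semicontinuous function

$$J_*(Q)=-\lim_{\epsilon\downarrow0}\limsup_{T\to\infty}\tfrac1T\log\mathbb P(\operatorname{dist}(L_T,Q)<\epsilon).$$

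Proposition 9 gives $J_*\le J$.

Suppose $J_*(Q)<\infty$. By (V1) and a diagonal choice, there are $T_n\to\infty$ and controls $v^n$ with $\frac12\mathbb E\|v^n\|^2\le(J_*(Q)+o(1))T_n$ and $L_{T_n}(X^n)\to Q$ in probability. Then $\mathbb EL_{T_n}(X^n)\to Q$. Lemma 6(ii) yields a stationary system with law $Q$ and cost at most $J_*(Q)$.

Thus $J=J_*$, and the infimum defining $J$ is attained when finite. The upper bound for compact sets follows by taking finite covers. Convexity follows by choosing between two systems with an independent coin that is measurable with respect to every $\mathcal F_t$.

If $H<\frac12$, Lemma 5 gives exponential tightness at speed $T$. So the upper bound extends to closed sets and $J$ is good [5, Lemma 1.2.18].

Finally, if $J(Q)=0$, then $Q$ is the law of a system of cost zero. By Proposition 7, $Q=\mathbb E\,\Pi_A$, with $A=0$ when $H<\frac12$. Conversely, $J(\Pi_a)=0$. This extends to all mixtures by convexity, lower semicontinuity, and continuity of $a\mapsto\Pi_a$. ∎

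## 6. Consequences

*Proof of Corollary 3.* Part (i) follows from Theorems 1 and 2(a) by contraction. The infima are attained when finite, and $S$ vanishes only at $0$. This identifies the zero set.

For (ii), consider the closed set of $\mu\in\mathcal P([0,1]\times\mathcal X)$ whose first marginal is Lebesgue measure. Let $\varphi^\mu$ solve
$$\varphi_s=\varphi_0+\int_{[0,s]\times\mathcal X}f(\varphi_r,y_0)\,\mu(dr,dy).$$
If $\mu_n\to\mu$, the functions $s\mapsto\int_{[0,s]\times\mathcal X}f(\varphi^\mu_r,y_0)\,d(\mu_n-\mu)$ are uniformly Lipschitz and tend to $0$ pointwise, hence uniformly. By Gronwall's lemma, $\varphi^{\mu_n}\to\varphi^\mu$. Since $U^\delta=\varphi^\mu$ for $\mu=\widehat L_{1/\delta}$, the contraction principle applies. ∎

Under (Add), the rate functions differ from the Markovian one in two concrete ways.

**For $H>\frac12$, $I$ is not convex.** The driver $Z$ is a function of the path, and $Z_t/t\to a$ under $\Pi_a$. So $\int_0^1\Pi_{\alpha(s)}ds$ determines the distribution of $\alpha$. The Hardy–Littlewood–Sobolev inequality gives $S(\alpha)\ge c\|\alpha\|^2_{L^{1/(1-H)}}$. Hence

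$$I\big((1-\epsilon)\Pi_0+\epsilon\Pi_a\big)\ge c|a|^2\epsilon^{2-2H}.$$

On the other hand, $I(\Pi_0)=0$, and $u=a\check g1_{(0,1)}$ shows that $I(\Pi_a)<\infty$. For $a\neq0$ and small $\epsilon$, this contradicts convexity.

**For $H<\frac12$, finite cost forces zero mean drift.** Suppose $J(Q)<\infty$ and $b(X_0)$ is integrable under $Q$. In a stationary system with law $Q$, (2) and (S3) give $\mathbb EZ_1=0$. The variable $X_1-X_0=\int_0^1b(X_t)dt+\sigma Z_1$ is an integrable difference of identically distributed variables, so it has mean zero. Hence $\mathbb E_Q\,b(X_0)=0$.

## References

1. E. Bolthausen, J.-D. Deuschel, Critical large deviations for Gaussian fields in the phase transition regime, I. *Ann. Probab.* 21 (1993).
2. M. Boué, P. Dupuis, A variational representation for certain functionals of Brownian motion. *Ann. Probab.* 26 (1998).
3. A. Budhiraja, On some extensions of the Boué–Dupuis variational formula. arXiv:2403.01562.
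4. A. Budhiraja, P. Dupuis, *Analysis and Approximation of Rare Events*. Springer, 2019.
5. A. Dembo, O. Zeitouni, *Large Deviations Techniques and Applications*, 2nd ed. Springer, 1998.
6. M. Donsker, S. R. S. Varadhan, Asymptotic evaluation of certain Markov process expectations for large time, I–IV. *Comm. Pure Appl. Math.* (1975–1983).
7. M. Donsker, S. R. S. Varadhan, Large deviations for stationary Gaussian processes. *Comm. Math. Phys.* 97 (1985).
8. P. Friz, M. Hairer, *A Course on Rough Paths*, 2nd ed. Springer, 2020.
9. S. Gailus, I. Gasteratos, Large deviations of slow-fast systems driven by fractional Brownian motion. arXiv:2210.03678.
10. M. Hairer, Ergodicity of stochastic differential equations driven by fractional Brownian motion. *Ann. Probab.* 33 (2005).
11. M. Hairer, J. Mattingly, M. Scheutzow, Asymptotic coupling and a general form of Harris' theorem with applications to stochastic delay equations. *Probab. Theory Related Fields* 149 (2011).
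12. M. Hairer, A. Ohashi, Ergodic theory for SDEs with extrinsic memory. *Ann. Probab.* 35 (2007).
13. Y. Inahama, Y. Xu, X. Yang, Large deviation principle for slow-fast system with mixed fractional Brownian motion. arXiv:2303.06626.
14. X.-M. Li, J. Sieber, Slow-fast systems with fractional environment and dynamics. arXiv:2012.01910.
15. G. Pagès, F. Panloup, Convergence rate of the occupation measure of classes of ergodic processes toward their invariant distribution in mean Wasserstein distance. arXiv:2605.05986.
16. S. Samko, A. Kilbas, O. Marichev, *Fractional Integrals and Derivatives*. Gordon and Breach, 1993.
17. B. Saussereau, Transportation inequalities for stochastic differential equations driven by a fractional Brownian motion. *Bernoulli* 18 (2012).
18. A. Valov, B. Meerson, Dynamical large deviations of the fractional Ornstein–Uhlenbeck process. arXiv:2412.02398.
19. M. Varvenne, Concentration inequalities for stochastic differential equations with additive fractional noise. arXiv:1901.03502.
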